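\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\numberwithin{equation}{section}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\nm}[2]{\langle|#1|\rangle_s^{#2}}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Sobolev stability for Klein--Gordon on tori]{Long Time Sobolev Stability for the Nonlinear Klein--Gordon Equation on Tori of Any Dimension}
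\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every mass, small solutions of the nonlinear Klein--Gordon equation on a flat torus of any dimension stay of size $\eps$ for times $\eps^{-r}$, with $r$ arbitrary, in the same Sobolev norm as the initial datum. In dimension $d\geq2$, earlier results on such time scales lose derivatives. The proof rests on a Birkhoff normal form without frequency truncation and on a non-resonant condition which keeps phase velocities away from the speed of light. On the standard torus a Sobolev index of order $r^{10}$ is enough, and for analytic nonlinearities we reach sub-exponentially long times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the small solutions of the nonlinear Klein--Gordon equation
\begin{equation}\label{KG}
u_{tt}-\Delta u+mu+f(x,u)=0,\qquad x\in\mb T^d=(\mb R/2\pi\mb Z)^d,
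\end{equation}
where $m>0$ and $f$ is a real smooth function with $f(x,u)=O(u^2)$. Put $\Lambda=(-\Delta+m)^{1/2}$ and
\begin{equation}\label{zdef}
z=\tfrac1{\sqrt2}\big(\Lambda^{1/2}u+\ii\Lambda^{-1/2}u_t\big)=\sum_az_ae^{\ii a\cdot x}.
\end{equation}
Then \eqref{KG} becomes $\dot z_a=-\ii\,\partial H/\partial\bar z_a$, with
\begin{equation}\label{Ham}
H=\sum_a\omega_a|z_a|^2+O(z^3),\qquad \omega_a=\sqrt{|a|^2+m}.
\end{equation}
The Sobolev norm $\|z\|_s$ is equivalent to the norm of $(u,u_t)$ in $H^{s+1/2}\times H^{s-1/2}$. The long time stability problem asks whether, for almost every $m$ and every $r$, there is $s_*$ such that for $s\geq s_*$ and small $\eps$,
\begin{equation}\label{stab}
\|z(0)\|_s\leq\eps\quad\Longrightarrow\quad\|z(t)\|_s\leq2\eps\quad\text{for }|t|\leq\eps^{-r}.
\end{equation}

For $d=1$, Birkhoff normal forms give a positive answer \cite{B03,BG06}; see also \cite{Bo96}, and \cite{BDGS07} for Zoll manifolds. Liu and Xiang \cite{LX} recently removed the truncation of Fourier modes from this theory. They measure a polynomial by the supremum of its coefficients, in a norm which is stable under Poisson brackets, and they charge each small divisor to a product of the modes involved. For monomials of zero momentum their non-resonant condition reads
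\begin{equation}\label{LXcond}
|\omega_{a_1}\pm\cdots\pm\omega_{a_l}|\geq\gamma\Big(\frac{j_1^*}{j_2^*\cdots j_l^*}\Big)^\tau,
\end{equation}
where $j_1^*\geq\dots\geq j_l^*$ are the numbers $1+|a_i|$ in decreasing order. The outcome is a complete normal form with explicit constants. For \eqref{KG} with $d=1$ it gives $s_*=O(r^4)$, and also sub-exponential times in the manner of \cite{BMP20}. For further time scales on the circle, see \cite{YL26}.

All these works need a lower bound for the small divisors which does not deteriorate with the two largest modes. For \eqref{KG} with $d\geq2$ there is no such bound, whatever the mass. Indeed, fix $b\neq0$ and let $a$ tend to infinity in the direction of a unit vector $e$. Then
\[
\omega_{a+b}-\omega_a-\omega_b+\omega_0\longrightarrow b\cdot e-(\omega_b-\omega_0),
\]
and the limit is zero for a suitable $e$, because $0<\omega_b-\omega_0<|b|$.

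The known results for $d\geq2$ are of two kinds. In \cite{DS04,D09,FZ10} the Sobolev norm is controlled up to times $\eps^{-r_0}$, where $r_0$ is limited by the dimension and the order of vanishing of $f$. Longer times were reached by Bernier, Faou and Gr\'ebert \cite{BFG20}, and then Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI25} proved existence up to time $\eps^{-r}$, for every $r$, on every compact manifold. In these two papers smallness is propagated only in a norm of lower index than that of the datum, so a growth of $\|z(t)\|_s$ is not excluded. Bambusi, Feola and Montalto \cite{BFM24} proved \eqref{stab} on general tori for a class of equations with superlinear frequencies, which does not contain \eqref{KG}. To our knowledge, \eqref{stab} has remained open for \eqref{KG} in every dimension $d\geq2$.

Here we prove \eqref{stab} in all dimensions. On the standard torus one can take
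\begin{equation}
s_*=O(r^{10}),
\end{equation}
see Theorem \ref{th41}. We obtain in fact $\|z(t)\|_s=\|z(0)\|_s+o(\eps)$, and we show that the distribution of the $H^s$ energy over the frequencies is almost frozen. For analytic $f$, letting $r$ and $s$ grow as $\eps\to0$, we reach the time
\begin{equation}
e^{(\ln\frac1\eps)^{1+\lambda}},\qquad 0<\lambda<\tfrac1{10},
\end{equation}
see Corollary \ref{co41}. Theorem \ref{th42} gives \eqref{stab} on every flat torus, with no Diophantine assumption on the metric and with a non-explicit $s_*$.

The analytic part of the proof comes from \cite{LX}. Their normal form makes no assumption on the frequencies, and its dependence on $\gamma$ and $r$ is explicit. We can therefore run it with the threshold $\gamma=\sqrt\eps$ and sort the surviving monomials afterwards. Following \cite{LX} again, we sort them by the product $j_3^*\cdots j_l^*$ rather than by $j_3^*$. Monomials for which this product exceeds $K$ are negligible. For the others, the small modes can be chosen in at most $K^{C}$ ways, with $C$ independent of $r$.

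The new part is the study of the resonances that remain. A high mode $a$ can take a momentum $b$ and a frequency $\Omega$ from the low modes only if $b\cdot a/|a|\approx\Omega$. Several such resonances, whose momenta span a space $V$, force the projection of $a/|a|$ on $V$ to be close to the \emph{phase velocity} $c\in V$ defined by $b\cdot c=\Omega$. The component of $a$ orthogonal to $V$ does not change, and its length is about $|a|\sqrt{1-|c|^2}$. So $|a|$ cannot drift unless $|c|$ is close to $1$, the speed of light. We show that for almost every mass
\begin{equation}\label{cone}
\big||c|^2-1\big|\geq K^{-\alpha}
\end{equation}
for all the relevant phase velocities. This replaces \eqref{LXcond} for the high modes.

Some other ideas have precedents. The use of almost conserved actions of clusters is as in \cite{BFM24}. The confinement mechanism is of Nekhoroshev type \cite{N77}, and our passage to nested subpaths is modelled on Bourgain's separation lemma \cite{Bo98}. Quadratic Diophantine conditions occur in the construction of periodic and quasi-periodic waves in \cite{Bo95,BB12}. The measure estimate for general flat tori follows the method of \cite{DS04}.

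The paper is arranged as follows. Section \ref{sec2} contains the notation and two abstract results. Theorem \ref{th21} derives stability from a suitable partition of the modes, and Theorem \ref{th22} constructs this partition from \eqref{cone}. Both are proved in Section \ref{sec3}. In Section \ref{sec4} we apply them to the standard torus and then to general flat tori. The Appendix collects elementary inequalities and two measure estimates.

\section{Statement of abstract results}\label{sec2}

Let $\mc L\subset\mb R^d$ be a lattice of rank $d$ whose nonzero vectors have length at least one. The letters $C,C_0,C_1,C_2$ denote positive constants depending only on $d$. For $j=(\delta,a)\in\{\pm1\}\times\mc L$ put $\bar j=(-\delta,a)$ and $\jp j=\jp a=1+|a|$. The phase space consists of the sequences $z=(z_j)$ with
\[
\|z\|_s^2=\sum_j\jp j^{2s}|z_j|^2<\infty .
\]
A point is \emph{real} if $z_{\bar j}=\overline{z_j}$, and then we write $z_{(1,a)}=z_a$. Functions and vector fields are called real if they respect this structure. The Hamiltonian vector field and the Poisson bracket are
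\[
(X_H)_j=-\ii\delta\frac{\partial H}{\partial z_{\bar j}},\qquad\{F,H\}=dF\cdot X_H .
\]

Fix real frequencies $(\omega_a)_{a\in\mc L}$ and put $H_0=\sum_a\omega_az_{(1,a)}z_{(-1,a)}$. For $\bj=(j_1,\dots,j_l)$ with $j_i=(\delta_i,a_i)$, let $z_{\bj}=z_{j_1}\cdots z_{j_l}$, let $j_1^*\geq\dots\geq j_l^*$ be the numbers $\jp{j_i}$ in decreasing order, and define
\[
\mc M(\bj)=\sum_i\delta_ia_i,\qquad\Omega(\bj)=\sum_i\delta_i\omega_{a_i},\qquad w(\bj)=\jp{\mc M(\bj)}\,j_3^*\cdots j_l^* .
\]
Homogeneous polynomials $f=\sum f_{\bj}z_{\bj}$ are always written with symmetric coefficients. For such an $f$, and for a series $F=\sum_{l\geq3}F_l$ with $F_l$ homogeneous of degree $l$, set
\begin{equation}\label{norm}
|f|_s=\sum_{b\in\mc L}\jp b^{2s}\sup_{\mc M(\bj)=b}|f_{\bj}|,\qquad\nm FR=\sum_{l\geq3}|F_l|_sR^{l-2}.
\end{equation}
These are the norms of \cite{LX} with indices $(0,2s)$.

Consider a partition of $\mc L$ into classes. Two entries of $\bj$ form a \emph{matched pair} if they have opposite signs and their modes lie in the same class. The partition is \emph{$(r,K,\gamma)$-admissible} if the following hold.
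\begin{enumerate}[({A}1)]
\item If $a,a'$ lie in the same class, then $\jp a\leq(1+1/K)\jp{a'}$.
\item Let $3\leq l\leq r+2$, $w(\bj)\leq K$ and $|\Omega(\bj)|<\gamma$. Then either all the entries of $\bj$ can be grouped into matched pairs, or two largest entries form a matched pair and $j_2^*>K$.
\end{enumerate}
For a class $\mc C$ put $\jp{\mc C}=\min_{a\in\mc C}\jp a$ and $J_{\mc C}=2\sum_{a\in\mc C}|z_a|^2$.

\begin{theorem}\label{th21}
There is $C_0$ with the following property. Let $s\geq6(d+1)$, and let $H=H_0+P$, where $P=\sum_{l\geq3}P_l$ is real and, for some $M\geq1$ and $R'>0$,
\begin{equation}\label{Pbound}
\nm PR\leq MR\qquad\text{for }R\leq R'.
\end{equation}
Let $r\geq1$ be an integer, $K\geq4s$, $0<\gamma\leq\min\{1,R'\}$, and assume that an $(r,K,\gamma)$-admissible partition is given. Let $\eps>0$ satisfy
\begin{equation}\label{kappa}
\kappa:=C_0r^3M\eps/\gamma\leq\tfrac12 ,
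\end{equation}
and let $Y$ be a real Lipschitz vector field on the real ball $\|z\|_s\leq3\eps$ with $\|Y\|_s\leq\eta$. Then the solution of $\dot z=X_H(z)+Y(z)$ with a real datum $\|z(0)\|_s\leq\eps$ exists for
\begin{equation}\label{time}
|t|\leq T:=\big(K^{-s/4}+\kappa^r+\eta\eps^{-2}\big)^{-1},
\end{equation}
and for these times
\begin{equation}\label{concl}
\|z(t)\|_s\leq2\eps,\qquad\sum_{\mc C}\jp{\mc C}^{2s}|J_{\mc C}(t)-J_{\mc C}(0)|\leq\kappa\eps^2 .
\end{equation}
\end{theorem}

The field $Y$ will be the Taylor remainder of a smooth nonlinearity. To express the absence of an energy cascade, put
\[
E_\mu(t)=\sum_{\jp j>\mu}\jp j^{2s}|z_j(t)|^2,\qquad\mu\geq0 .
\]

\begin{corollary}\label{co21}
In the setting of Theorem \ref{th21}, for all $\mu\geq0$ and $|t|,|t'|\leq T$,
\[
E_{(1+1/K)\mu}(t)\leq E_\mu(t')+(4\kappa+16s/K)\eps^2 .
\]
\end{corollary}

We now specialize to $\omega_a=\sqrt{|a|^2+m}$. An \emph{$(r,N)$-step} is a pair $(b,\Omega)$, where $b\in\mc L$, $0<|b|\leq N$, and $\Omega=\Omega(\bj)$ for some $\bj$ of length at most $r$ with $\prod_i\jp{j_i}\leq N$. No relation between $b$ and $\bj$ is imposed. Given $(r,N)$-steps $(b_\nu,\Omega_\nu)$, $1\leq\nu\leq n$, with linearly independent $b_\nu$, their \emph{phase velocity} is the unique vector
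\[
c\in{\rm span}(b_1,\dots,b_n)\quad\text{with}\quad b_\nu\cdot c=\Omega_\nu,\quad1\leq\nu\leq n .
\]
Let $\mc V(r,N)$ be the set of all these vectors. Our non-resonant conditions are the following.
\begin{enumerate}[({N}1)]
\item If $\bj$ has length at most $r+2$, $\prod_i\jp{j_i}\leq N$ and $|\Omega(\bj)|<N^{-\alpha_1}$, then the entries of $\bj$ can be grouped into pairs $(1,a),(-1,a')$ with $\big||a|-|a'|\big|\leq N^{-d-1}$.
\item $\big||c|^2-1\big|\geq N^{-\alpha_2}$ for every $c\in\mc V(r,N)$.
\end{enumerate}
The first is the usual weak condition, with a loss in the largest mode.

\begin{theorem}\label{th22}
There is $C_1$ with the following property. Let $r,\alpha_1,\alpha_2$ be positive integers, and assume that (N1) and (N2) hold for all integers $N\geq N_0$. Then for every integer $K\geq\max\{N_0,2^r,m,C_1\}$ and every $\gamma\leq K^{-C_1\alpha_1\alpha_2}$ there is an $(r,K,\gamma)$-admissible partition.
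\end{theorem}

\section{Proof of the abstract theorems and the corollary}\label{sec3}

Lemmas \ref{le31}--\ref{le34} are adapted from \cite[Section 3]{LX}. We prove them in the form needed here. For $1\leq i\leq l$ put
\[
w_i(\bj)=\jp{\mc M(\bj)}\,\frac{\prod_{k\neq i}\jp{j_k}}{\max_{k\neq i}\jp{j_k}} .
\]
Then $w_i\geq w\geq1$. If $j_i$ is not one of two chosen largest entries, then also $w_i\geq j_2^*$.

\begin{lemma}\label{le31}
There is $\rho=\rho(d)\geq1$ such that, for $s\geq6(d+1)$, $K\geq1$ and $f$ homogeneous of degree $l\geq3$,
\begin{equation}\label{multi}
l\sum_{w_1(\bj)\geq K}\jp{j_1}^{2s}|f_{\bj}|\,|y_{j_1}z_{j_2}\cdots z_{j_l}|\leq K^{-s/4}|f|_s\|y\|_s(\rho\|z\|_s)^{l-1}.
\end{equation}
In particular, $\|X_F(z)\|_s\leq R\nm FR$ whenever $\rho\|z\|_s\leq R$.
\end{lemma}
\begin{proof}
By symmetry, at the cost of a factor $l-1$, we may sum only over the $\bj$ with $\jp{j_2}\geq\jp{j_k}$ for $k\geq3$. With $b=\mc M(\bj)$ we then have $w_1=\jp b\prod_{k\geq3}\jp{j_k}$, and Lemma \ref{A1} gives
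\[
\jp{j_1}^s\leq\jp{j_1}^s(w_1/K)^{s/4}\leq K^{-s/4}\jp b^{2s}\jp{j_2}^s\prod_{k\geq3}\jp{j_k}^{11s/12}.
\]
Fix $b,j_3,\dots,j_l$. Each of $j_1,j_2$ determines the other up to two choices, so the sum of $\jp{j_1}^s|y_{j_1}|\jp{j_2}^s|z_{j_2}|$ is at most $2\|y\|_s\|z\|_s$. Since $s/6\geq d+1$, the Cauchy--Schwarz inequality and Lemma \ref{A2} give $\sum_j\jp j^{11s/12}|z_j|\leq\rho_0\|z\|_s$ with $\rho_0=\rho_0(d)\geq1$. As $2l(l-1)\leq4^{l-1}$, we get \eqref{multi} with $\rho=4\rho_0$. The last assertion follows by duality from the case $K=1$.
\end{proof}

\begin{lemma}\label{le32}
If $f,g$ are homogeneous of degrees $l,l'$, then $|\{f,g\}|_s\leq2ll'|f|_s|g|_s$.
\end{lemma}
\begin{proof}
Let $f^*(b)$ and $g^*(b)$ be the suprema in \eqref{norm}. Before symmetrization, the coefficient of $z_{\bj'}z_{\bj''}$ in $\{f,g\}$ is $-\ii ll'\sum_j\delta f_{\bj',j}\,g_{\bj'',\bar j}$. Each value $b'$ of $\mc M(\bj',j)$ is taken by two indices $j$, and the momenta of $(\bj',j)$ and $(\bj'',\bar j)$ add up to $b=\mc M(\bj',\bj'')$. So this coefficient is bounded by $2ll'\sum_{b'}f^*(b')g^*(b-b')$. Symmetrization preserves the bound, and $\jp b\leq\jp{b'}\jp{b-b'}$.
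\end{proof}

Let $\Phi_\chi$ be the time one flow of $X_\chi$, and let $\ad_\chi f=\{f,\chi\}$. As Taylor series at the origin, $f\circ\Phi_\chi=\sum_n\ad_\chi^nf/n!$.

\begin{lemma}\label{le33}
Let $\chi,f$ be homogeneous of degrees $k,l\geq3$. If $x:=2k|\chi|_sR^{k-2}$ satisfies $(k-2)x\leq\frac12$, then
\[
\sum_{n\geq0}\frac1{n!}\nm{\ad_\chi^nf}R\leq e^{2lx}|f|_sR^{l-2}\leq|f|_s(e^{6x}R)^{l-2}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{le32}, the sum is at most $|f|_sR^{l-2}$ times
\[
\sum_{n\geq0}\frac{x^n}{n!}\prod_{i=0}^{n-1}\big(l+i(k-2)\big)=\big(1-(k-2)x\big)^{-l/(k-2)}\leq e^{2lx}.
\]
The second inequality follows from $l\leq3(l-2)$.
\end{proof}

\begin{lemma}[Iterative Lemma]\label{le34}
Suppose that there are finitely many modes, that \eqref{Pbound} holds and that $\gamma\leq R'$. Put $R_*=\gamma/(300r^3M)$. There are real homogeneous polynomials $\chi_k$ of degree $k$, $3\leq k\leq r+2$, with
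\begin{equation}\label{chi}
|\chi_k|_sR_*^{k-2}\leq4MR_*/\gamma,
\end{equation}
such that $\phi=\Phi_{\chi_3}\circ\dots\circ\Phi_{\chi_{r+2}}$ satisfies, near the origin,
\begin{equation}\label{NF}
H\circ\phi=H_0+\ms Z+\ms R .
\end{equation}
Here $\ms Z$ is a polynomial of degree at most $r+2$ which contains only monomials with $|\Omega(\bj)|<\gamma$, the series $\ms R$ starts in degree $r+3$, and for $R\leq R_*$,
\begin{equation}\label{ZR}
\nm{\ms Z}R\leq4MR,\qquad\nm{\ms R}R\leq4MR\,(R/R_*)^r .
\end{equation}
\end{lemma}
\begin{proof}
Put $R_k=2^{1-(k-2)/r}R_*$ for $2\leq k\leq r+2$. We construct Hamiltonians $H_0+F^{(k)}$, starting from $F^{(2)}=P$, such that all monomials of $F^{(k)}$ of degree at most $k$ have $|\Omega|<\gamma$, and
\begin{equation}\label{ind}
\nm{F^{(k)}}{R_k}\leq2^{1+(k-2)/r}MR_*\leq4MR_* .
\end{equation}
For $k=2$ this is \eqref{Pbound}. Let $F=F^{(k-1)}$, and let $g$ be the part of $F_k$ made of the monomials with $|\Omega|\geq\gamma$. Both $|g|_s$ and $|F_k-g|_s$ are at most $|F_k|_s$. Define $\chi=\chi_k$ by $\chi_{\bj}=\ii g_{\bj}/\Omega(\bj)$ on these monomials. Then $\chi$ is real, $\{H_0,\chi\}=-g$, and $|\chi|_s\leq|F_k|_s/\gamma$, which gives \eqref{chi}. Moreover $(H_0+F)\circ\Phi_\chi=H_0+F^{(k)}$ with
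\[
F^{(k)}=\sum_{n\geq0}\frac{\ad_\chi^n(F-g)}{n!}+\sum_{n\geq1}\Big(\frac1{n!}-\frac1{(n+1)!}\Big)\ad_\chi^ng .
\]
All terms with $n\geq1$ have degree greater than $k$, so $F^{(k)}$ has the required form. Since $k\leq3r$, we have $x:=2k|\chi|_sR_k^{k-2}\leq8kMR_*/\gamma\leq0.08/r^2$. Hence $(k-2)x\leq\frac12$ and $e^{6x}\leq e^{2kx}\leq2^{1/r}$. Lemma \ref{le33} now gives
\[
\nm{F^{(k)}}{R_k}\leq\nm F{R_{k-1}}+(e^{2kx}-1)|F_k|_sR_k^{k-2}\leq2^{1/r}\nm F{R_{k-1}},
\]
which is \eqref{ind}. Finally $R_{r+2}=R_*$, and splitting $F^{(r+2)}$ by degree gives \eqref{ZR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th21}]
We first keep only the modes $|a|\leq n$, restricting $P$ and projecting $Y$. The hypotheses are preserved, and no estimate below depends on $n$.

Take $C_0=10^5\rho^2$ and $R=8\rho\eps$, so that $R/R_*\leq\kappa\leq\frac12$. By Lemma \ref{le31} and \eqref{chi}, on the complex ball $\|z\|_s\leq8\eps$,
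\[
\sum_k\sup\|X_{\chi_k}\|_s\leq8MR^2/\gamma\leq\kappa\eps/100 .
\]
Therefore $\phi$ and $\phi^{-1}$ are holomorphic on the ball of radius $7\eps$ and move its points by at most $\kappa\eps/100$. The identity \eqref{NF} holds on this ball by analytic continuation. By Cauchy's estimate, $\|D\phi^{-1}\|\leq2$ on the ball of radius $2\eps$.

Let $\theta(a)=\pm\jp{\mc C}^{2s}$ for $a\in\mc C$, with an arbitrary sign for each class, and let $\mc N=2\sum_a\theta(a)|z_a|^2$. Then $\{\mc N,H_0\}=0$ and $\{\mc N,z_{\bj}\}=2\ii\sum_i\delta_i\theta(a_i)\,z_{\bj}$. We claim that every monomial of $\ms Z$ satisfies
\begin{equation}\label{cancel}
\Big|\sum_i\delta_i\theta(a_i)\Big|\leq\sum_{i:\ w_i(\bj)>K}\jp{j_i}^{2s}.
\end{equation}
If $w(\bj)>K$, every $i$ occurs on the right side. Otherwise (A2) applies, and matched pairs cancel on the left side. Either nothing remains, or the remaining entries have $w_i\geq j_2^*>K$. This proves \eqref{cancel}. By symmetry and \eqref{multi}, at real points with $\rho\|z\|_s\leq R$,
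\[
|\{\mc N,\ms Z\}(z)|\leq2K^{-s/4}\|z\|_s\,R\nm{\ms Z}R .
\]

Suppose that $\|z\|_s\leq2\eps$ between the times $0$ and $t$, where $|t|\leq T$. The point $z'=\phi^{-1}(z)$ satisfies $\|z'\|_s\leq3\eps$ and $\dot z'=X_{H_0+\ms Z+\ms R}(z')+D\phi^{-1}(z)Y(z)$. By Lemma \ref{le31} and \eqref{ZR},
\[
\Big|\frac d{dt}\mc N(z')\Big|\leq6\eps\big(4MR^2K^{-s/4}+4MR^2\kappa^r+2\eta\big)\leq\frac{24MR^2\eps}T\leq\frac{\kappa\eps^2}{2T}.
\]
Also $|\mc N(z)-\mc N(z')|\leq5\eps\|z-z'\|_s\leq\kappa\eps^2/20$. Hence $|\mc N(z(t))-\mc N(z(0))|\leq\kappa\eps^2$. Choosing the signs in $\theta$, we get the second inequality of \eqref{concl}. By (A1) and $K\geq4s$, it implies
\[
\|z(t)\|_s^2\leq(1+1/K)^{2s}(1+\kappa)\eps^2<3\eps^2 .
\]
By continuity, \eqref{concl} holds for all $|t|\leq T$.

It remains to remove the truncation. Let $z^n$ be the truncated solution, and $\pi_n$ the projection on $|a|\leq n$. The field $X_P+Y$ has a Lipschitz constant $\ell$ on the real ball of radius $3\eps$, so the full equation has a unique local solution $z$. As long as $z$ stays in this ball and $|t|\leq T$, Duhamel's formula gives
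\[
\|z(t)-z^n(t)\|_s\leq\|(1-\pi_n)z(t)\|_s+\ell\,\Big|\int_0^t\|z-z^n\|_s\,dt'\Big| .
\]
By Gronwall's lemma $z^n\to z$ uniformly on compact time intervals. Thus $z$ satisfies \eqref{concl} and extends to $|t|\leq T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co21}]
Consider the classes which meet $\{\jp a>(1+1/K)\mu\}$. By (A1) they are contained in $\{\jp a>\mu\}$. Applying \eqref{concl} at the times $t$ and $t'$ to these classes, we get
\[
E_{(1+1/K)\mu}(t)\leq(1+1/K)^{2s}\big(E_\mu(t')+2\kappa\eps^2\big).
\]
Now use $(1+1/K)^{2s}\leq1+4s/K\leq2$ and $E_\mu(t')\leq4\eps^2$.
\end{proof}

We turn to Theorem \ref{th22}, and work under its hypotheses. Write $\mc V=\mc V(r,K)$ and $Q=K^{\alpha_2+C_2}$. By Lemma \ref{A2} and (N2), we can fix the integer $C_2$ so that
\begin{equation}\label{Q}
Q\geq\max\{K,31,\#\mc V\},\qquad\big||c|^2-1\big|\geq1/Q\quad(c\in\mc V),\qquad10K\sum_\nu|b_\nu^*|\leq Q .
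\end{equation}
The last inequality is for the dual basis $(b_\nu^*)$ of any independent family of lattice vectors $b_\nu$ of length at most $K$, taken in their span. The next lemma is the main step of the paper.

\begin{lemma}\label{le35}
Let $L\geq Q^{4d+2}$ and $\gamma\leq1/L$. Join two points $a,a'\in\mc L$ with $|a|,|a'|>L$ by an edge if there is an $(r,K)$-step $(b,\Omega)$ such that
\[
a'-a=b,\qquad|\omega_{a'}-\omega_a-\Omega|<\gamma .
\]
Then every point $a$ of the connected component of $a_0$ satisfies $|a-a_0|<|a_0|/Q$.
\end{lemma}
\begin{proof}
Write $\hat a=a/|a|$. We have $0\leq\omega_a-|a|\leq m/(2|a|)$ and $0\leq|a+b|-|a|-b\cdot\hat a\leq|b|^2/(2|a|)$. Hence an edge from $a$ with step $(b,\Omega)$ satisfies
\begin{equation}\label{edge}
|b\cdot\hat a-\Omega|\leq2K^2/L .
\end{equation}
Put $\ell=|a_0|$ and $D_i=\ell Q^{-4i-1}$ for $0\leq i\leq d$, so that $D_i\geq K$. Suppose that the conclusion fails. Take a path from $a_0$ and stop it when it first reaches a distance at least $D_0$ from $a_0$. This path $\mc P_0$ has diameter at least $D_0$, and its vertices satisfy $\ell/2\leq|a|\leq2\ell$.

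\emph{Step 1: choice of a subpath.} The \emph{span} of a path is the space generated by the vectors $b$ of its edges. If $i<d$ and $\mc P_i$ has a subpath of diameter at least $D_{i+1}$ with a strictly smaller span, call it $\mc P_{i+1}$. The span of $\mc P_i$ is nonzero and has dimension at most $d-i$, so this process stops at some $i\leq d-1$. We obtain a path $\mc P$ of diameter at least $D_i$ and span $V$, all of whose subpaths of diameter at least $D_{i+1}$ have span $V$. Let $\Pi$ be the orthogonal projection on $V$, and put
\[
\vartheta=D_{i+1}/\ell,\qquad\text{so that}\qquad K/L\leq\vartheta\leq Q^{-5}.
\]

\emph{Step 2: $\Pi\hat a$ is almost constant on $\mc P$.} Let $a$ be a vertex of $\mc P$. Adding edges one at a time, we find a subpath through $a$ with diameter between $D_{i+1}$ and $2D_{i+1}$. It contains edges with steps $(b_\nu,\Omega_\nu)$ such that the $b_\nu$ form a basis of $V$. These edges start at points $a_\nu$ with $|\hat a_\nu-\hat a|\leq2|a_\nu-a|/|a|\leq8\vartheta$. By \eqref{edge}, $|b_\nu\cdot\hat a-\Omega_\nu|\leq10K\vartheta$. Let $c(a)\in\mc V$ be the phase velocity of these steps. By \eqref{Q},
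\begin{equation}\label{pin}
|\Pi\hat a-c(a)|=\Big|\sum_\nu(b_\nu\cdot\hat a-\Omega_\nu)b_\nu^*\Big|\leq Q\vartheta .
\end{equation}
For consecutive vertices $a,a'$ we have $|\hat a-\hat a'|\leq4K/\ell\leq Q\vartheta$, and so $|c(a)-c(a')|\leq3Q\vartheta$. After erasing loops, any two of the points $c(a)$ are thus linked by at most $\#\mc V-1$ jumps of length at most $3Q\vartheta$. It follows that
\begin{equation}\label{osc}
|\Pi\hat a-\Pi\hat a'|\leq3Q^2\vartheta\qquad\text{for all vertices }a,a'\text{ of }\mc P .
\end{equation}

\emph{Step 3: $|a|$ is almost constant on $\mc P$.} Put $p(a)=1-|\Pi\hat a|^2\geq0$. By \eqref{pin}, $p(a)$ differs from $1-|c(a)|^2$ by at most $3Q\vartheta\leq1/(2Q)$. So \eqref{Q} gives $p(a)\geq1/(2Q)$. The vector $a-\Pi a$ is the same for all vertices of $\mc P$, and its squared length is $|a|^2p(a)$. With \eqref{osc} we get
\[
\Big|\frac{|a|}{|a'|}-1\Big|\leq\Big|\frac{|a|^2}{|a'|^2}-1\Big|=\frac{|p(a')-p(a)|}{p(a)}\leq12Q^3\vartheta .
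\]
Finally $a-a'=(|a|-|a'|)\Pi\hat a+|a'|(\Pi\hat a-\Pi\hat a')$. Hence
\[
|a-a'|\leq2\ell(12Q^3+3Q^2)\vartheta\leq30Q^3D_{i+1}<D_i
\]
for all vertices of $\mc P$. This contradicts the choice of $\mc P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th22}]
Put $L_0=Q^{4d+2}$ and $N=L_0^4$. For $C_1\geq(16d+8)(1+C_2)$ we have $\gamma\leq N^{-\alpha_1}$. There are at most $(6L_0+1)^d\leq N^d$ lattice points with $|a|\leq3L_0$. So we can choose $L\in[L_0,2L_0]$ at distance greater than $N^{-d-1}$ from every number $|a|$.

On $\{|a|\leq L\}$, take the classes of the equivalence relation generated by $\big||a|-|a'|\big|\leq N^{-d-1}$. On each of them $|a|$ varies by at most $1/N$. On $\{|a|>L\}$, take the connected components of Lemma \ref{le35}. Then (A1) holds.

Let $\bj$ be as in (A2), ordered so that $|a_1|\geq|a_2|\geq\cdots$. We have
\[
|\delta_1a_1+\delta_2a_2|\leq|\mc M(\bj)|+\sum_{i\geq3}|a_i|\leq w(\bj)\leq K .
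\]
Suppose that $|a_2|\leq L$. Then $\prod_i\jp{j_i}\leq K(1+L)(1+L+K)\leq N$, and (N1) groups the entries into pairs. The partner of $a_1$ has length at most $L$, so $|a_1|\leq L$ by the choice of $L$. Thus all the pairs are matched.

Suppose that $|a_2|>L$, so that $j_2^*>K$. Since $\omega_{a_1}+\omega_{a_2}>2L$ and $\sum_{i\geq3}\omega_{a_i}\leq2rK\leq L$, we must have $\delta_1=-\delta_2$. If $a_1\neq a_2$, then $\big(a_1-a_2,\,-\delta_1\sum_{i\geq3}\delta_i\omega_{a_i}\big)$ is an $(r,K)$-step which gives an edge from $a_2$ to $a_1$. In either case $j_1,j_2$ form a matched pair. This proves (A2).
\end{proof}

\section{Applications}\label{sec4}

\subsection{The Klein--Gordon equation on the standard torus}

Consider \eqref{KG} with $d\geq1$, so that $\mc L=\mb Z^d$. In the variables \eqref{zdef},
\[
E_\mu(t)=\sum_{\jp a>\mu}\jp a^{2s}\big(\omega_a|\hat u(t,a)|^2+\omega_a^{-1}|\hat u_t(t,a)|^2\big),\qquad\|z(t)\|_s^2=E_0(t).
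\]

\begin{theorem}\label{th41}
There are a constant $A=A(d)$ and a set $\ms M\subset(0,\infty)$ of full measure with the following property. Let $m\in\ms M$, let $f\in C^\infty(\mb T^d\times\mb R;\mb R)$ with $f(x,u)=O(u^2)$, let $r$ be a positive integer and $s\geq Ar^{10}$. There is $\eps_*>0$ such that, if $\|z(0)\|_s\leq\eps\leq\eps_*$, then the solution of \eqref{KG} exists for $|t|\leq\eps^{-r}$ and satisfies
\begin{equation}\label{main1}
\|z(t)\|_s\leq2\eps .
\end{equation}
Moreover, with $\beta=1/(Ar^9)$, for all $\mu\geq0$ and $|t|,|t'|\leq\eps^{-r}$,
\begin{equation}\label{main2}
E_{(1+\eps^\beta)\mu}(t)\leq E_\mu(t')+\eps^{2+\beta}.
\end{equation}
In particular, $\big|\|z(t)\|_s^2-\|z(0)\|_s^2\big|\leq\eps^{2+\beta}$.
\end{theorem}

When $f$ is analytic, the order of the normal form may depend on $\eps$.

\begin{corollary}\label{co41}
Let $m\in\ms M$, let $f=O(u^2)$ be real analytic near $\mb T^d\times\{0\}$, and let $0<\lambda<1/10$. For small $\eps$ put $s=A\lceil(\ln\frac1\eps)^\lambda\rceil^{10}$. If $\|z(0)\|_s\leq\eps$, then the solution of \eqref{KG} exists and satisfies $\|z(t)\|_s\leq2\eps$ for
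\[
|t|\leq e^{(\ln\frac1\eps)^{1+\lambda}} .
\]
\end{corollary}

We begin with the nonlinearity. The next lemma holds on any flat torus.

\begin{lemma}\label{le41}
Let $s\geq6(d+1)$.
\begin{enumerate}[(i)]
\item If $f$ is smooth and $n\geq1$, then \eqref{KG} has the form $\dot z=X_{H_0+P}+Y$, where \eqref{Pbound} holds with $R'=1$ and some $M$, and $Y$ is Lipschitz near the origin with $\|Y(z)\|_s=O(\|z\|_s^{n+2})$.
\item If $f$ is analytic, one can take $Y=0$ and $M=(Bs)^{3s}$, where $B$ and $R'$ do not depend on $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sum_{l\geq3}F_l(x)u^l$ be the Taylor series of $\int_0^uf(x,v)\,dv$, and let $P_l$ be the mean value of $F_lu^l$ on the torus. Since $u=\sum_j(2\omega_a)^{-1/2}z_je^{\ii\delta a\cdot x}$, the coefficients of $P_l$ are $\hat F_l(-\mc M(\bj))\prod_i(2\omega_{a_i})^{-1/2}$. Hence
\[
|P_l|_s\leq(4m)^{-l/4}\sum_b\jp b^{2s}|\hat F_l(b)| .
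\]
For (i), take $P=P_3+\dots+P_{n+2}$. The rest of $f$ is $u^{n+2}g(x,u)$ with $g$ smooth, and the assertions on $Y$ are the standard product and composition estimates in $H^s$, $s>d/2$. For (ii), take the whole series. There are $B_1,\sigma>0$ with $|\hat F_l(b)|\leq B_1^le^{-\sigma|b|}$. Since $\sum_b\jp b^{2s}e^{-\sigma|b|}\leq C\sup_b\jp b^{2s+d+1}e^{-\sigma|b|}\leq(B_2s)^{3s}$, the claim follows.
\end{proof}

Next we verify the non-resonant conditions, uniformly in $r$.

\begin{lemma}\label{le42}
Let $\mc L=\mb Z^d$. There is an integer $C$ such that for almost every $m>0$ there is $N(m)$ with the following property. For all $r\geq1$ and all integers $N\geq\max\{N(m),2^r\}$, conditions (N1) and (N2) hold with $\alpha_1=Cr^3$ and $\alpha_2=Cr^6$.
\end{lemma}
\begin{proof}
Fix $r$ and $N\geq\max\{3,2^r\}$. By Lemma \ref{A2}, there are at most $N^C$ tuples $\bj$ in (N1), and at most $N^C$ systems of steps in (N2). They are indexed independently of $m$.

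If $\bj$ cannot be grouped into pairs with opposite signs and $|a|=|a'|$, then $\Omega(\bj)$ is a nontrivial integer combination of at most $r+2$ distinct functions $\sqrt{|a|^2+m}$. The coefficients are bounded by $r+2$.

For a system of steps, let $\Gamma=(b_\nu\cdot b_{\nu'})$ and $\vec\Omega=(\Omega_\nu)$. Then $\Gamma$ is an integer matrix, $1\leq\det\Gamma\leq N^{2d}$, and $|c|^2=\vec\Omega\cdot\Gamma^{-1}\vec\Omega$. Hence
\[
G=(|c|^2-1)\det\Gamma
\]
is an integer quadratic form in $n\leq dr$ distinct frequencies $\omega_{(1)},\dots,\omega_{(n)}$, minus an integer. Each $\omega_{(i)}^2$ differs from $\omega_{(1)}^2$ by an integer. So $G$ is an integer combination of $1$, $\omega_{(1)}^2$ and the products $\omega_{(i)}\omega_{(k)}$, $i<k$, with coefficients bounded by $N^C$. By Lemma \ref{A3} these at most $2+d^2r^2$ functions are linearly independent, and $G\not\equiv0$.

Apply Lemma \ref{A4} to all these functions, with a fixed power of $N$ in place of $N$ and with $B$ large depending on $d$. We have $q=O(r)$ in the first case and $q=O(r^2)$ in the second. Thus (N1) and (N2) hold, with the stated exponents, for all $m\in[1/N,N]$ outside a set of measure at most $N^{-3}$. These measures are summable over $r\leq\log_2N$ and $N$, and the Borel--Cantelli lemma concludes the proof.
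\end{proof}

\begin{proof}[Proof of Theorem \ref{th41}]
Let $\ms M$ be the set given by Lemma \ref{le42}. We use Theorems \ref{th21} and \ref{th22} at the order $4r$. The corresponding number $\alpha=C_1\alpha_1\alpha_2$ equals $A'r^9$ with $A'=A'(d)$. Take $A=\max\{32A',6(d+1)\}$, so that $s\geq32r\alpha$, and put
\[
\gamma=\eps^{1/2},\qquad K=\lfloor\eps^{-1/(2\alpha)}\rfloor .
\]
Then $\gamma\leq K^{-\alpha}$. Take $P$ and $Y$ from Lemma \ref{le41}(i) with $n=4r$. For small $\eps$ we have $\eps\leq1/27$ and
\begin{equation}\label{small}
\begin{gathered}
K\geq\max\{N(m),2^{4r},m,C_1,4s\},\\
\gamma\leq R',\qquad C_0(4r)^3M\leq\eps^{-1/6},\qquad\eta\leq\eps^{2r+2}.
\end{gathered}
\end{equation}
Theorem \ref{th22} provides a $(4r,K,\gamma)$-admissible partition, and Theorem \ref{th21} applies with $\kappa\leq\eps^{1/3}$. Since $K\geq\eps^{-1/(4\alpha)}$, we have $K^{-s/4}\leq\eps^{2r}$. Therefore
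\[
T\geq\big(2\eps^{2r}+\eps^{4r/3}\big)^{-1}\geq\eps^{-r},
\]
which proves \eqref{main1}. As $\beta<1/(4\alpha)$, for small $\eps$ we also have $1/K\leq\eps^\beta$ and $4\kappa+16s/K\leq\eps^\beta$. So \eqref{main2} follows from Corollary \ref{co21}. The last assertion is the case $\mu=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co41}]
Put $r=\lceil(\ln\frac1\eps)^\lambda\rceil$ and repeat the proof of \eqref{main1}, now with Lemma \ref{le41}(ii). We only have to check \eqref{small}. Here $\eta=0$ and $R'$ is fixed. Since $10\lambda<1$, we have $\ln M=O(s\ln s)=o(\ln\frac1\eps)$. Furthermore $\ln K$ is of order $(\ln\frac1\eps)^{1-9\lambda}$, so $\ln K/r\to\infty$. Hence \eqref{small} holds for small $\eps$. The stability time is at least $\eps^{-r}\geq e^{(\ln\frac1\eps)^{1+\lambda}}$.
\end{proof}

\subsection{The Klein--Gordon equation on a general flat torus}

Now pose \eqref{KG} on an arbitrary flat torus, whose Fourier modes form a lattice $\mc L$. A common dilation of $x$ and $t$ multiplies $m$ and $f$ by a constant. So we may assume that the nonzero vectors of $\mc L$ have length at least one.

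\begin{theorem}\label{th42}
Fix a flat torus. For almost every $m>0$ and every positive integer $r$ there are $s_*$ and $\beta>0$ with the following property. For every smooth real $f=O(u^2)$, every $s\geq s_*$ and all small enough $\eps$, the solutions of \eqref{KG} with $\|z(0)\|_s\leq\eps$ exist for $|t|\leq\eps^{-r}$ and satisfy \eqref{main1} and \eqref{main2}.
\end{theorem}

Only the measure estimate has to be changed.

\begin{lemma}\label{le43}
For almost every $m>0$ and every $r$ there are $\alpha_1,\alpha_2,N_0$ such that (N1) and (N2) hold for all integers $N\geq N_0$.
\end{lemma}
\begin{proof}
Fix $r$ and a compact interval $J\subset(0,\infty)$. We use Lemma \ref{A5}, with a fixed large power $N'$ of $N$ in place of $N$.

For (N1), fix $l\leq r+2$ and the signs, and take $G=\sum_i\delta_i\sqrt{y_i^2+m}$ with $y\in[0,\infty)^l$. By Lemma \ref{A3}, the set $\mc Y_0$ consists of the $y$ whose entries can be grouped into equal pairs with opposite signs. If $(|a_i|)_i$ is at distance less than $1/N'$ from $\mc Y_0$, then the conclusion of (N1) holds, since $2/N'\leq N^{-d-1}$. Otherwise Lemma \ref{A5} applies to $\Omega(\bj)$.

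For (N2), write $c=\sum_\nu\Omega_\nu b_\nu^*=\sum_{i=1}^{dr}c_i\omega_{a_i}$, where each $c_i$ is zero or one of the vectors $\pm b_\nu^*$. By Lemma \ref{A2}, $|c_i|\leq CN^{d-1}$. Take $G=\big|\sum_ic_i\sqrt{y_i^2+m}\big|^2-1$, with parameters $(c_i,y_i)\in\mb R^d\times[0,\infty)$. By Lemma \ref{A3}, $\mc Y_0$ is empty.

For each large $N$ there are at most $N^C$ conditions. Taking $B$ large, we find $\alpha_1,\alpha_2$ such that all of them hold outside a subset of $J$ of measure at most $N^{-2}$. Apply the Borel--Cantelli lemma, and then let $r$ and $J$ run over countable families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th42}]
Take $\alpha_1,\alpha_2,N_0$ from Lemma \ref{le43} at the order $4r$, and put $\alpha=C_1\alpha_1\alpha_2$. The proof of Theorem \ref{th41} applies with $N_0$ in place of $N(m)$, with $s_*=\max\{32r\alpha,6(d+1)\}$ and $\beta=1/(5\alpha)$.
\end{proof}

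\begin{remark}
On the standard torus, the conclusion of Theorem \ref{th42} also holds for explicit masses such as $m=e$ and $m=\pi$. Mahler \cite{M32} proved that for these numbers and each $D$ there are $c_D,w_D>0$ such that $|p(m)|\geq c_Dh^{-w_D}$ for all nonzero $p\in\mb Z[X]$ of degree at most $D$ and height at most $h$. Let $G\not\equiv0$ be one of the functions in the proof of Lemma \ref{le42}. Multiply together the functions obtained from $G$ by all changes of sign of its frequencies. Each factor is an analytic continuation of $G$, so the product is a nonzero polynomial in $\mb Z[m]$. Its degree is bounded in terms of $r$ and $d$. Its height and the values of the factors are bounded by a power of $N$ depending only on $r$ and $d$. Hence $|G(m)|\geq N^{-\alpha}$ for some $\alpha=\alpha(r,d,m)$ and all large $N$, which gives (N1) and (N2).
\end{remark}

\section*{Appendix}

The first lemma is a form of \cite[Appendix, Lemma 3]{LX}.

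\begin{alemma}\label{A1}
If $\jp{j_2}\geq\jp{j_k}$ for $3\leq k\leq l$, then $\jp{j_1}\leq\jp{\mc M(\bj)}\jp{j_2}\prod_{k\geq3}\jp{j_k}^{2/3}$.
\end{alemma}
\begin{proof}
For $t\geq2$ one has $2-1/t\leq t^{2/3}$, as is seen by comparing the values at $t=2$ and the derivatives. Hence $1+x+y\leq(1+x)(1+y)^{2/3}$ if $x\geq y$ and either $y=0$ or $y\geq1$. By induction, $1+\sum_{k\geq2}|a_k|\leq\jp{j_2}\prod_{k\geq3}\jp{j_k}^{2/3}$. Finally $\jp{j_1}\leq\jp{\mc M(\bj)}\big(1+\sum_{k\geq2}|a_k|\big)$.
\end{proof}

\begin{alemma}\label{A2}
\begin{enumerate}[(i)]
\item There are at most $(2N+1)^d$ points of $\mc L$ with $|a|\leq N$, and $\sum_j\jp j^{-d-1}\leq C$.
\item If $N\geq2^r$, there are at most $N^C$ tuples $\bj$ of length at most $r+2$ with $\prod_i\jp{j_i}\leq N$. Consequently there are at most $N^C$ systems of at most $d$ $(r,N)$-steps.
\item If $b_1,\dots,b_n\in\mc L$ are independent and $|b_\nu|\leq N$, then the dual basis of their span satisfies $|b_\nu^*|\leq CN^{d-1}$.
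\end{enumerate}
\end{alemma}
\begin{proof}
The open balls of radius $1/2$ around the lattice points are disjoint, which gives (i). The number of tuples in (ii) is at most
\[
\sum_{l\leq r+2}\sum_{\bj}\Big(\frac N{\prod_i\jp{j_i}}\Big)^{d+1}\leq(r+2)C^{r+2}N^{d+1},
\]
and $N\geq2^r$ absorbs the first two factors. For (iii), the lattice generated by the $b_\nu$ has no nonzero vector shorter than one, so its covolume is at least $1/C$ by Minkowski's theorem. The length of $b_\nu^*$ is the volume spanned by the other $n-1$ vectors divided by this covolume.
\end{proof}

\begin{alemma}\label{A3}
Let $y_1,\dots,y_n\geq0$ be distinct and $\omega_i=\sqrt{y_i^2+m}$. On any interval of $(0,\infty)$, the products $\prod_{i\in S}\omega_i$, $S\subset\{1,\dots,n\}$, are linearly independent over $\mb R[m]$. Moreover $\big|\sum_ic_i\omega_i\big|^2-1\not\equiv0$ for any $c_i\in\mb R^d$, whether or not the $y_i$ are distinct.
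\end{alemma}
\begin{proof}
Analytic continuation around $m=-y_i^2$ changes the sign of $\omega_i$ and of no other $\omega_k$. A linear relation therefore persists under all changes of sign, and averaging over the signs isolates each of its terms. For the second assertion, first merge the terms with equal $y_i$. The component of the function along $S=\emptyset$ is then $\sum_i|c_i|^2(y_i^2+m)-1$. This is not the zero polynomial: if the coefficient of $m$ vanishes, it equals $-1$.
\end{proof}

\begin{alemma}\label{A4}
Let $N\geq3$, $q\leq N$ and $B\geq1$. Let $g_1,\dots,g_q$ be linearly independent functions $g_\nu=\sqrt{\pi_\nu}$, where $\pi_\nu(m)$ is a product of at most two factors $m+\lambda$ with integers $0\leq\lambda\leq N$. Let $G=\sum n_\nu g_\nu$, with integers $|n_\nu|\leq N$ not all zero. Then, with an absolute constant $C$,
\[
\big|\{m\in[1/N,N]:|G(m)|<N^{-CBq^3}\}\big|\leq N^{-B}.
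\]
\end{alemma}
\begin{proof}
On $[1/N,N]$ we have $g_\nu\geq1/N$ and $\pi_\nu\leq4N^2$. Cauchy's estimate on discs of radius $1/(2N)$ gives $|g_\nu^{(k)}|\leq N^{5q}$ and $|G^{(k)}|\leq N^{7q}$ for $k\leq q$.

For $g=\sqrt\pi$ one has $g^{(k)}=g\,p_k/(2\pi)^k$, where $p_0=1$ and $p_{k+1}=2\pi p_k'+(1-2k)\pi'p_k$. Thus $p_k\in\mb Z[m]$ has degree at most $k$. The Wronskian is therefore
\[
W=\det\big(g_\nu^{(k)}\big)_{0\leq k<q,\ 1\leq\nu\leq q}=\Delta\prod_\nu g_\nu(2\pi_\nu)^{-q},
\]
with $\Delta\in\mb Z[m]$ of degree at most $2q^2$. The $g_\nu$ are analytic and independent, so $\Delta\neq0$. Put $\xi=N^{-B-4}$, and call $m$ \emph{good} if it is at distance at least $\xi$ from the roots of $\Delta$. The other points have measure at most $4q^2\xi\leq N^{-B}/2$. At a good point $|\Delta|\geq\xi^{2q^2}$, because the leading coefficient is a nonzero integer.

The cofactors of $W$ are bounded by $N^{6q^2}$, and some $|n_\nu|\geq1$. Cramer's rule therefore gives, at each good point,
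\[
\max_{k<q}|G^{(k)}(m)|\geq2\sigma,\qquad\sigma=N^{-C'Bq^2},
\]
with an absolute constant $C'$. Cut $[1/N,N]$ into at most $2N^{7q+1}/\sigma$ intervals of length at most $\sigma N^{-7q}$. On each interval containing a good point there is $k<q$ with $|G^{(k)}|\geq\sigma$ throughout.

We use the standard sublevel estimate \cite{CCW99}: if $k\geq1$ and $|G^{(k)}|\geq\sigma$ on an interval, then the set where $|G|\leq\zeta$ has measure at most $C''k(\zeta/\sigma)^{1/k}$, with $C''$ absolute. For $k=0$ and $\zeta<\sigma$ this set is empty. So for $\zeta<\sigma$, the good points with $|G|<\zeta$ have measure at most $2C''qN^{7q+1}\sigma^{-1}(\zeta/\sigma)^{1/q}$. This is at most $N^{-B}/2$ for $\zeta=N^{-CBq^3}$ and $C$ large.
\end{proof}

\begin{alemma}\label{A5}
Let $\mc Y\subset\mb R^n$ be closed and semi-algebraic, and let $J$ be a compact interval. Let $G(y,m)$ be continuous and semi-algebraic on $\mc Y\times J$, and analytic in $m$. Put $\mc Y_0=\{y:G(y,\cdot)\equiv0\}$. For every positive integer $B$ there is $\alpha$ such that, for all large $N$,
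\[
\big|\{m\in J:|G(y,m)|<N^{-\alpha}\}\big|\leq N^{-B}
\]
whenever $y\in\mc Y$, $|y|\leq N$ and ${\rm dist}(y,\mc Y_0)\geq1/N$. The last condition is void if $\mc Y_0=\emptyset$.
\end{alemma}
\begin{proof}
Let $g(N)$ be the minimum of $\max_{m\in I}|G(y,m)|$ over these $y$ and over the closed intervals $I\subset J$ of length $N^{-B-1}$. If there is no such $y$, there is nothing to prove. By compactness and analyticity, $g(N)>0$. We use three standard facts \cite{BCR98}. The function $g$ is semi-algebraic by the Tarski--Seidenberg theorem. A positive semi-algebraic function on a half-line is at least $N^{-\alpha}$ for some $\alpha$ and all large $N$. The number of components of $\{m\in J:|G(y,m)|<\zeta\}$ is at most a constant $n_0$ independent of $y$ and $\zeta$. For $\zeta=N^{-\alpha}$ each component has length at most $N^{-B-1}$, so the measure is at most $N^{-B}$ once $N\geq n_0$.
\end{proof}

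\end{document}
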